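\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathscr{F}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\Heff}{H_{\mathrm{eff}}}
\newcommand{\Es}{E_{\mathrm{self}}}
\newcommand{\As}{A^{\mathrm s}}
\newcommand{\id}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

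\title{Coulomb Dynamics with Renormalized Masses\\
in Nonrelativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ spinless charges minimally coupled to the quantized Maxwell field,
with an ultraviolet cutoff and no infrared cutoff. Charges and bare masses are
arbitrary and fixed. The only large parameter is the distance $L$ between the
particles, whose energy differs from the sum of their self-energies by $\Or(1/L)$.

We prove that, away from close encounters, a product of dressed particles evolves
according to the $N$-body Schr\"odinger equation with Coulomb potentials. In this
equation the charges are unchanged and the masses are the renormalized ones,
defined by the curvature of the one-particle energy--momentum relations. The
approximation holds in norm, with an error of order
$L^{-1/2+\delta}+\abs{t}L^{-2+\delta}$ for every $\delta>0$, and so covers almost
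$L^{1/2}$ periods of the Coulomb motion.

For charges of equal sign no assumption on encounters is needed. For arbitrary
signs we deduce that dressed wave packets follow the collision-free solutions of
Newton's equations with the renormalized masses.
\end{abstract}

\section{Introduction}

The masses which appear in the Schr\"odinger equation of atomic physics are
measured quantities. They include the inertia of the field that each charge
carries along, and therefore differ from the bare masses of nonrelativistic quantum
electrodynamics (the Pauli-Fierz model). For slow particles this change of the
masses is expected to be, at leading order, the only effect of the transverse
photons, however strong the coupling.

The known derivations of the many-body Schr\"odinger equation from the field theory
do not test this expectation, because they use limits in which the field part of
the mass becomes negligible compared with the bare one. Our aim is to prove it for
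spinless particles, with charges, bare masses and ultraviolet cutoff held fixed.

We use units with $\hbar=c=1$. The one-photon space is
\[
\hh:=\{f\in L^2(\R^3;\mathbb{C}^3):k\cdot f(k)=0\},
\]
$\F$ is the bosonic Fock space over $\hh$, and $\Hf=\dG(\abs k)$, $\Pf=\dG(k)$ are
the energy and the momentum of the field. The form factor
$\hat\varphi\in C_0^\infty(\R^3)$ is real, radial and supported in
$\abs k\le\Lambda$, with $\hat\varphi(0)=(2\pi)^{-3/2}$. In particular there is
\emph{no infrared cutoff}. Let $P_\perp(k)$ be the projection orthogonal to $k$,
let $G^a\in\hh$, $a=1,2,3$, be the columns of the matrix
\[
G(k):=\hat\varphi(k)(2\abs k)^{-1/2}P_\perp(k),
\]
and let $\tau_x$ be multiplication by $\E^{-\I k\cdot x}$. The vector potential in
the Coulomb gauge is $A(x):=a(\tau_xG)+a^*(\tau_xG)$. On $L^2(\R^{3N})\otimes\F$ we
consider
\begin{equation}\label{H}
H:=\sum_{j=1}^N\frac{\big(p_j-e_jA(x_j)\big)^2}{2m_j}+\Hf
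+\sum_{j<l}e_je_lV_\varphi(x_j-x_l)+\frac1L U\Big(\frac xL\Big),
\end{equation}
where $p_j=-\I\nabla_{x_j}$, $e_j\in\R$, $m_j>0$, and
$V_\varphi(x)=\int\abs{\hat\varphi(k)}^2\abs k^{-2}\E^{\I k\cdot x}dk$ is the
smeared Coulomb potential. The external potential $U$ is real, smooth and bounded
together with all its derivatives. It may be zero, in which case $H$ does not
depend on $L$. The operator $H$ is self-adjoint on $D(\Delta)\cap D(\Hf)$ for all
values of the parameters \cite{Hi1}.

We first recall the limits which have been treated before and then describe ours.

\subsection{The limits $c\to\infty$ and $m\to\infty$}

Davies \cite{Da} obtained pair potentials from the Nelson model in a weak coupling
limit, and C\'ardenas and Mitrouskas \cite{CaMi} did so without ultraviolet cutoff.
For the Pauli-Fierz model the corresponding limit is $c\to\infty$
(\cite{Sp}, chapter 20). A second possibility is to let the bare masses tend to
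infinity. This was done for the Nelson model by Teufel \cite{Teu1} and by Tenuta
and Teufel \cite{TeTe}, and for the Pauli-Fierz model by Tenuta \cite{Ten}. In all
these works the relative change of the masses tends to zero. Where it is visible at
all, it is a second order perturbation, of the same size as the Darwin term.

At fixed coupling, effective dynamics are known for \emph{one} particle. Teufel and
Spohn \cite{TeSp} treat massive bosons. Bach, Chen, Faupin, Fr\"ohlich and Sigal
\cite{BCFFS} treat one electron in a slowly varying potential, with massless
photons and a sufficiently small charge. For two particles, Dybalski and Pizzo
\cite{DyPi} construct scattering states in the weakly coupled, infrared regular
Nelson model. We know of no derivation of an interacting $N$-body dynamics from
\eqref{H} with fixed charges and masses, even for small charges.

\subsection{The limit $L\to\infty$}

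With all parameters fixed, charges can stay slow only if they stay far apart. At
distance $L$ the Coulomb energy is of order $L^{-1}$, the velocities it produces
are of order $L^{-1/2}$, and the period of the motion is of order $L^{3/2}$. This
is the regime studied by Kunze and Spohn \cite{KuSp} in classical electrodynamics.

The $j$th particle alone, at total momentum $P$, is described by
\[
h_j(P):=\frac{\big(P-\Pf-e_jA(0)\big)^2}{2m_j}+\Hf,\qquad
E_j(P):=\inf\operatorname{spec}h_j(P).
\]
The following facts define its photon cloud and its renormalized mass.

\begin{prop}[see propositions \ref{gap} and \ref{mass}]
For every $e_j$ and $m_j$ the operator $h_j(0)$ has a normalized ground state
$\Omega_j$, unique up to a phase. There is $M_j\in[m_j,\infty)$ such that, for
every $\delta>0$,
\[
E_j(P)=E_j(0)+\frac{P^2}{2M_j}+\Or(\abs P^{4-\delta}),\qquad P\to0 .
\]
\end{prop}

We put $\Es:=\sum_jE_j(0)$ and define on $L^2(\R^{3N})$
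\begin{equation}\label{Heff}
\Heff:=\sum_{j=1}^N\frac{p_j^2}{2M_j}+V_L,\qquad
V_L(x):=\sum_{j<l}\frac{e_je_l}{4\pi\abs{x_j-x_l}}+\frac1LU\Big(\frac xL\Big).
\end{equation}

To turn a wave function into a state of the field theory we attach the cloud
$\Omega_j$ to the point $x_j$. Let $y=\I\nabla_k$ be the photon position and
$\theta_L:=\theta(y/L)$, where $\theta\in C_0^\infty(\{\abs y<1/2\})$,
$0\le\theta\le1$, and $\theta=1$ near the origin. Let $d(x)$ be the smallest of the
distances $\abs{x_j-x_l}$, $j\ne l$ (with $d=\infty$ if $N=1$). If $d(x)\ge L$, the
map
\[
\jmath_x:\hh^{\oplus N}\to\hh,\qquad
\jmath_x(f_1,\dots,f_N):=P_\perp\sum_{j=1}^N\tau_{x_j}\theta_Lf_j,
\]
is a contraction, since the summands have disjoint supports in $y$. The Fock space
over $\hh^{\oplus N}$ is $\F^{\otimes N}$, so we can set
\[
\Xi(x):=\Gamma(\jmath_x)(\Omega_1\otimes\dots\otimes\Omega_N)\in\F,\qquad
(J\psi)(x):=\chi_L(x)\psi(x)\,\Xi(x).
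\]
Here $\chi_L(x):=\prod_{j<l}\zeta(\abs{x_j-x_l}/L)$, and $\zeta:\R\to[0,1]$ is
smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The map $J$ is a
contraction. The size of the energy is measured by the norms
\[
\norm\psi_n:=\norm{(1+L\abs{\Heff})^n\psi},
\]
and close encounters are detected on the shell $S_L:=\{x:L\le d(x)\le2L\}$.

\begin{theorem}\label{main}
For every $\delta>0$ there are $n$, $C$ and $L_0$ such that the following holds for
$L\ge L_0$. If $d(x)\ge L$, then $1-CL^{-1/2+\delta}\le\norm{\Xi(x)}\le1$. If
$\psi\in D(\Heff^n)$ and $\psi_t:=\E^{-\I t\Heff}\psi$, then for all $t\in\R$
\begin{equation}\label{mainbound}
\begin{split}
\big\lVert\E^{-\I t(H-\Es)}J\psi-J\psi_t\big\rVert
&\le CL^\delta\big(L^{-1/2}+L^{-2}\abs t\big)\norm\psi_n\\
&\quad+\frac CL\,\bigg\lvert\int_0^t\norm{\nabla\psi_s}_{L^2(S_L)}\,ds\bigg\rvert .
\end{split}
\end{equation}
\end{theorem}

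The last term involves only the solution of the Schr\"odinger equation
\eqref{Heff}. Repulsion makes it negligible.

\begin{cor}[see corollary \ref{like}]
Suppose that $e_je_l>0$ for all $j\neq l$, and let
$\mathcal E<\inf U+\min_{j<l}e_je_l/8\pi$. For normalized $\psi$ in the spectral
subspace $\{\Heff\le\mathcal E/L\}$, the left-hand side of \eqref{mainbound} is
$\Or\big(L^\delta(L^{-1/2}+L^{-2}\abs t)\big)$ for all $t$.
\end{cor}

For arbitrary signs, corollary \ref{newton} shows that dressed wave packets follow
the solutions of Newton's equations with the masses $M_j$.

\begin{remark}
The first line of \eqref{mainbound} is small for $\abs t\le L^{2-2\delta}$, which
is almost $L^{1/2}$ periods. Since the estimate is in norm, it controls phases and
interference as well as trajectories. The Darwin interaction and the quartic part
of $E_j(P)$ are formally of order $L^{-2}$, so we expect that the exponent $2$
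cannot be improved. We do not prove this.
\end{remark}

\begin{remark}
The map $J$ commutes with permutations of identical particles, so the theorem
applies to bosons and to spinless fermions. Spin is excluded because we use the
inequality $E_j(P)\ge E_j(0)$ and a positivity property of the semigroup. The
constants are not explicit, since one step is a compactness argument.
\end{remark}

The difficulty is that the dressing is neither small nor protected by a gap. For
nonzero velocity the fiber Hamiltonian does not even have a ground state
\cite{HaHe}. We split the field at the frequency $\kappa=L^{-1+\delta}$. The photons
above $\kappa$ are strongly coupled. However, they produce a gap larger than the
kinetic energy, and their clouds have radius $\kappa^{-1}\ll L$. Each particle can
therefore be given a private copy of them, and its cloud can be expanded in powers
of the momentum. The gap alone bounds the fourth order coefficient of the energy by
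$\kappa^{-1}$, which is useless here. The central estimate, lemma \ref{log},
replaces this by a power of $\log\kappa^{-1}$ for every charge. The photons below
$\kappa$ are shared by all particles, but are weakly coupled. We remove them with
the first order dressing of \cite{TeTe,Ten}, in which an auxiliary infrared cutoff
costs only a logarithm.

Several other tools have a history. The expansion of an almost invariant subspace
in noncommuting slow variables is the method of space-adiabatic perturbation theory
\cite{Teu2}. Maps of the form $\Gamma(\jmath)$ come from \cite{DeGe}, and photon
clouds are localized in a similar way in \cite{GLL,LiLo}. The ground state
$\Omega_j$ was constructed for all charges, with a sharp ultraviolet cutoff, by
Hasler and Siebert \cite{HaSi}. Like them, we draw bounds on the velocity from
$E_j(P)\ge E_j(0)$ and use the compactness method of \cite{GLL}. The existence of
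the renormalized mass is known for small charge \cite{BCFS,FrPi}. For large charge
we have found only lower bounds \cite{Fu}, so we prove what we need.

Section \ref{prelim} collects estimates on the fiber Hamiltonians, and section
\ref{single} studies one dressed charge. The dressing operator for $N$ charges is
built in section \ref{dressing}. Theorem \ref{main} and its corollaries are proved
in section \ref{effective}. The appendix shows that $M_j$ is finite.

\section{Preliminary facts}\label{prelim}

We fix some notation and derive the consequences of the energy inequality which
replace a smallness assumption on the charge. The symbol $\lesssim$ means $\le$ up
to a constant independent of $\kappa$, $L$, $t$ and the momenta. We write $\preceq$
if a fixed power of $\ell:=\log\kappa^{-1}$ is allowed as well.

\subsection{Fock space}

The pointwise annihilation operator $a(k)$ has three components and is transverse.
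We denote by $\Nn$ the number operator and by $\Nn_{<\rho}$ the number of photons
with $\abs k<\rho$, so that
$\norm{\Nn_{<\rho}^{1/2}\psi}^2=\int_{\abs k<\rho}\norm{a(k)\psi}^2dk$.

Let $\iota$ be a contraction between two one-photon spaces. The operator
$\dG(\iota,r)$ acts on $n$ photons as
$\sum_i\iota\otimes\dots\otimes r\otimes\dots\otimes\iota$, with $r$ in the $i$th
place. Sector by sector one checks that
\begin{gather}
\Gamma(\iota)a^*(f)=a^*(\iota f)\Gamma(\iota),\qquad
a(g)\Gamma(\iota)=\Gamma(\iota)a(\iota^*g),\label{gamma1}\\
\norm{\dG(\iota,r)\Phi}\le\norm{(\Nn+1)^{1/2}\,r\,a(\cdot)\Phi},\label{gamma2}\\
1-\Gamma(B)\le\dG(1-B)\qquad\text{if }0\le B\le1.\label{gamma3}
\end{gather}
In \eqref{gamma2} the operator $r$ acts on the variable $k$ of the function
$k\mapsto a(k)\Phi$.

\subsection{The fiber Hamiltonians}

Until the end of section \ref{single} there is one particle, and we omit the index
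$j$. The parameter $\kappa\ge0$ is always taken sufficiently small. Put
$G_\kappa(k):=\zeta(\abs k/\kappa)G(k)$, $G_0:=G$,
$A_\kappa:=a(G_\kappa)+a^*(G_\kappa)$, and
\begin{gather*}
w_\kappa(P):=\frac{P-\Pf-eA_\kappa}m,\qquad
h_\kappa(P):=\frac m2w_\kappa(P)^2+\Hf,\\
E_\kappa(P):=\inf\operatorname{spec}h_\kappa(P),\qquad
K_\kappa(P):=h_\kappa(P)-E_\kappa(0).
\end{gather*}
Thus $h_0=h$ and $E_0=E$. For $\kappa>0$, the Fock space $\F_\kappa\subset\F$ of
the photons with $\kappa\le\abs k\le\Lambda$ reduces $h_\kappa(P)$.

We use the following results of Hiroshima (\cite{Hi2}, theorem 2.2 and section 3).
They hold for every $e$ and every real, even form factor in $C_0^\infty$, hence
for every $\kappa$.
\begin{itemize}
\item[(H1)] $h_\kappa(P)$ is self-adjoint on $D(\Hf)\cap D(\Pf^2)$.
\item[(H2)] $E_\kappa(P)\ge E_\kappa(0)$, that is, $K_\kappa(P)\ge0$.
\item[(H3)] The kernel of $K_\kappa(0)$ has dimension at most one.
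\item[(H4)] $\F$ can be identified with the $L^2$ space of a probability measure in
such a way that, for each $s>0$,
$\ip f{\E^{-sh(P)}g}=\mathbb E\big[\E^{\I P\cdot b}\ip f{T_bg}\big]$. The random
vector $b\in\R^3$ and the random positivity preserving contraction $T_b$ do not
depend on $P$.
\end{itemize}
In (H4) the identification is the Schr\"odinger representation composed with
$\E^{\I\pi\Nn/2}$, and the expectation is over a Brownian path with endpoint $b$.

Since $\norm{(A_0-A_\kappa)(\Hf+1)^{-1/2}}\lesssim\kappa^{1/2}$, we have
$\pm(h_\kappa(P)-h_0(P))\lesssim\kappa^{1/2}(h_0(P)+1)$ as forms. Therefore
\begin{equation}\label{formconv}
E_\kappa(P)\to E(P)\quad(\kappa\to0),\qquad K_0(0)\le2K_\kappa(0)+C\kappa^{1/2}.
\end{equation}
Also, $w_\kappa(P)(K_\kappa(P)+1)^{-1/2}$ is bounded uniformly in $\kappa$ and $P$.

\begin{lemma}\label{velocity}
Omitting the index $\kappa$, for $\lambda>0$ and all $P,k$ we have
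\begin{gather}
\norm{(K(P)+\lambda)^{-1/2}w(P)(K(P)+\lambda)^{-1/2}}\lesssim\lambda^{-1/2},
\label{vel}\\
K(P-k)\le2K(P)+k^2/m,\qquad E(P)\le E(0)+P^2/2m.\label{shift}
\end{gather}
If $\abs P\le m/3$, then
\begin{equation}\label{landau}
E(P-k)+\abs k/2\ge E(P),
\end{equation}
and for $\kappa>0$ the restriction of $h_\kappa(P)$ to $\F_\kappa$ has spectral
bottom $E_\kappa(P)$.
\end{lemma}

\begin{proof}
By (H2), $K(P+q)=K(P)+q\cdot w(P)+q^2/2m\ge0$ for all $q$, so
\begin{equation}\label{basic}
\pm q\cdot w(P)\le K(P)+q^2/2m.
\end{equation}
The choice $\abs q^2=\lambda$ gives \eqref{vel}, and $q=k$ gives the first part of
\eqref{shift}. By \eqref{basic} the expectation of $w(0)$ tends to zero along a
minimizing sequence for $h(0)$, which gives the second part.

For \eqref{landau} we may assume $E(P-k)<E(P)$. If $\abs k\ge\abs P$, then
$E(P)-E(P-k)\le P^2/2m\le\abs P\abs k/2m$. If $\abs k<\abs P$, we use
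\eqref{basic} at $P-k$ with $q=k\abs P/\abs k$ and get
\[
h(P)\le h(P-k)+\frac{\abs k}{\abs P}\Big(K(P-k)+\frac{P^2}{2m}\Big)+\frac{k^2}{2m}.
\]
On a minimizing sequence for $h(P-k)$ this yields
$E(P)-E(P-k)\le3\abs P\abs k/2m$.

Finally, let $f(P)\ge E_\kappa(P)$ be the spectral bottom on $\F_\kappa$. It is
continuous, because $f(P)-P^2/2m$ is concave. The photons outside $\F_\kappa$ are
uncoupled, so $E_\kappa(P)$ is the infimum of $f(P-q)+u$ over their momenta $q$ and
energies $u\ge\abs q$. By \eqref{landau}, $f(P-q)+u\ge E_\kappa(P)+u/2$. Hence
$u\to0$ along a minimizing sequence, and $E_\kappa(P)=f(P)$.
\end{proof}

The commutation relations and $G_\kappa(k)k=0$ give the pull-through formula (see,
e.g., \cite{HaSi}). If $\psi\in D(h_\kappa(P))$ and
$\xi:=(h_\kappa(P)-z)\psi\in D(\Hf^{1/2})$, then for almost every $k$
\begin{equation}\label{pull}
\big(h_\kappa(P-k)+\abs k-z\big)a(k)\psi=a(k)\xi+eG_\kappa(k)w_\kappa(P)\psi .
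\end{equation}

\begin{lemma}\label{compare}
Let $0<\kappa_1,\kappa_2\le\kappa$ and $P^2\le\kappa$. If $\psi_n$ is a normalized
vector in the spectral subspace $\{h_{\kappa_1}(P)\le E_{\kappa_1}(P)+1/n\}$, then
\[
\limsup_{n\to\infty}\,\ip{\psi_n}{h_{\kappa_2}(P)\psi_n}\le E_{\kappa_1}(P)+C\kappa^2.
\]
In particular $\abs{E_\kappa(P)-E(P)}\lesssim\kappa^2$ for $P^2\le\kappa$.
\end{lemma}

\begin{proof}
Quantities without index refer to $\kappa_1$, and $w=w(P)$. Let
$g:=G_{\kappa_1}-G_{\kappa_2}$ and $B:=a(g)+a^*(g)$. The function $g$ vanishes near
$k=0$ and for $\abs k\geq2\kappa$, and $\abs g\lesssim\abs k^{-1/2}$. We have
$h_{\kappa_2}(P)-h(P)=eB\cdot w+e^2B^2/2m$. By transversality
$\sum_a[a(g^a),w^a]$ is a number of size $\Or(\kappa^2)$, and
$\norm g^2\lesssim\kappa^2$. Hence
\begin{equation}\label{diff}
\ip{\psi_n}{(h_{\kappa_2}(P)-h(P))\psi_n}\lesssim
\abs{\ip{a(g)\psi_n}{w\psi_n}}+\norm{a(g)\psi_n}^2+\kappa^2 .
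\end{equation}
By \eqref{landau}, $R(k):=(h(P-k)+\abs k-E(P))^{-1}\le2/\abs k$. By \eqref{pull},
$a(k)\psi_n=eR(k)G_{\kappa_1}(k)w\psi_n$, up to a term which tends to zero in
$L^2(\operatorname{supp}g)$.

Put $\lambda:=\abs k+P^2$. From \eqref{shift} we get
$K(P)+\lambda\lesssim(1+P^2/\abs k)R(k)^{-1}$. For large $n$ and
$k\in\operatorname{supp}g$ we also have
$\norm{(K(P)+\lambda)^{1/2}\psi_n}^2\lesssim\lambda$, so that
$\norm{(K(P)+\lambda)^{-1/2}w\psi_n}\lesssim1$ by \eqref{vel}. Thus
\[
\norm{R(k)^{1/2}w\psi_n}^2\lesssim1+P^2/\abs k .
\]
In the limit $n\to\infty$ the first term in \eqref{diff} is therefore bounded by
\[
\int_{\abs k\le2\kappa}\abs k^{-1}(1+P^2/\abs k)\,dk\lesssim\kappa^2,
\]
and in the same way $\norm{a(g)\psi_n}\lesssim\kappa^{3/2}$. This proves the first
statement. Exchanging $\kappa_1$ and $\kappa_2$ gives
$\abs{E_{\kappa_1}(P)-E_{\kappa_2}(P)}\lesssim\kappa^2$. We put $\kappa_2=\kappa$
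and let $\kappa_1\to0$, using \eqref{formconv}.
\end{proof}

\section{The dressed charge}\label{single}

We now study the ground state at zero momentum and its response to a small
momentum. We write $K_\kappa:=K_\kappa(0)$ and $v:=w_\kappa(0)$, and for
$\mu>0$
\[
\norm\psi_{\pm\mu}:=\norm{(K_\kappa+\mu)^{\pm1/2}\psi}.
\]
Then \eqref{vel} reads $\norm{v\psi}_{-\mu}\lesssim\mu^{-1/2}\norm\psi_{+\mu}$. For
$\abs k\le\Lambda$ and $\mu\ge\abs k$, \eqref{shift} shows that $K_\kappa(-k)+\mu$
and $K_\kappa+\mu$ bound each other up to constants.

\subsection{The spectral gap}

\begin{lemma}\label{low}
Let $\kappa\ge0$, $0<\eta\le1$ and $\Pi_\eta:=\id(K_\kappa\le\eta)$. For
$\abs k\ge2\eta$ the operator $a(k)\Pi_\eta$ is bounded and norm continuous in $k$.
It vanishes for $\abs k>\Lambda$, and $\norm{a(k)\Pi_\eta}\lesssim\abs k^{-1}$.
\end{lemma}

\begin{proof}
Let $R(k):=(K_\kappa(-k)+\abs k)^{-1}\le\abs k^{-1}$. Iterating \eqref{pull} gives
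\[
a(k)\Pi_\eta=e\sum_{n\ge0}R(k)^{n+1}G_\kappa(k)\,v\,K_\kappa^n\Pi_\eta,
\]
since the remainder after $n$ steps is $\Or(2^{-n})$ in $L^2(\abs k\ge2\eta)$. The
series converges geometrically and its terms are continuous. For
$\abs k\le\Lambda$, \eqref{vel} with $\lambda=\abs k$ gives
$\norm{R(k)v\Pi_\eta}\lesssim\abs k^{-1/2}$, and
$\abs{G_\kappa(k)}\lesssim\abs k^{-1/2}$.
\end{proof}

\begin{proposition}\label{gap}
The operator $h(0)$ has a normalized ground state $\Omega$. For small $\kappa>0$,
the restriction of $K_\kappa$ to $\F_\kappa$ has the simple eigenvalue $0$, with
normalized eigenvector $\Omega_\kappa$, and no other spectrum in $[0,\kappa/2]$.
With a suitable phase,
\begin{equation}\label{close}
\norm{\Omega-\Omega_\kappa}\lesssim\kappa^{1/2},\qquad
\norm{\Nn_{<2\kappa}^{1/2}\Omega_\kappa}\lesssim\kappa^{1/2}.
\end{equation}
For every $0<\rho\le1/4$ there is $C_\rho$ such that, for $\kappa\le\kappa(\rho)$
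and all $\psi\perp\Omega_\kappa$ in the form domain,
\begin{equation}\label{poincare}
\norm\psi\le2\norm{\Nn_{<\rho}^{1/2}\psi}+C_\rho\norm{K_\kappa^{1/2}\psi}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof $\Pi_\eta$ refers to $\kappa=0$, and $\Pi_0$ projects on the kernel
of $K_0$. Let $\Gamma_\rho:=\Gamma(\id_{\abs k\ge\rho})$.

We claim that $\Gamma_\rho\Pi_{\rho/2}$ is compact. Let $\psi$ range over the unit
ball of $\operatorname{Ran}\Pi_{\rho/2}$. By lemma \ref{low}, the functions
$k\mapsto\id_{\abs k\ge\rho}\,a(k)\psi$ are supported in $\abs k\le\Lambda$ and are
equicontinuous under translations in $L^2$. By symmetry and the Kolmogorov--Riesz
theorem, the $n$-photon components of $\Gamma_\rho\psi$ form a precompact set for
each $n$. Since $\Nn\Gamma_\rho\le\Hf/\rho$, the components with large $n$ are
uniformly small. This proves the claim.

As $\Pi_\eta\to\Pi_0$ strongly, we can choose $\eta>0$ with
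$\norm{\Gamma_\rho(\Pi_\eta-\Pi_0)}\le\rho/2$. Now we use
$1-\Gamma_\rho\le\Nn_{<\rho}$, $1-\Pi_\eta\le K_0/\eta$ and \eqref{formconv}. For
$\kappa\le\kappa(\rho)$ and all $\psi$ in the form domain this gives
\begin{equation}\label{poincare0}
(1-\rho)\norm\psi\le\norm{\Pi_0\psi}+\norm{\Nn_{<\rho}^{1/2}\psi}
+C_\rho\norm{K_\kappa^{1/2}\psi}.
\end{equation}

Let $X_\kappa$ be the spectral subspace $\{K_\kappa\le\kappa/2\}$ in $\F_\kappa$.
It is nonzero by lemma \ref{velocity}. For $\psi\in X_\kappa$, lemma \ref{low} gives
$\norm{\Nn_{<\rho}^{1/2}\psi}\lesssim\rho^{1/2}\norm\psi$ for all $\rho$, and hence
\[
\norm{\Pi_0\psi}\ge\big(1-C\rho^{1/2}-C_\rho\kappa^{1/2}\big)\norm\psi .
\]
So $\Pi_0$ is injective on $X_\kappa$ for small $\kappa$. By (H3), both $X_\kappa$
and $\operatorname{Ran}\Pi_0$ have dimension one. This gives $\Omega$,
$\Omega_\kappa$, the gap and the second bound in \eqref{close}. Since $\rho$ is
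arbitrary, $\Omega_\kappa\to\Omega$ if we choose $\ip\Omega{\Omega_\kappa}>0$. Then
\eqref{poincare} follows from \eqref{poincare0}.

For $\kappa'<\kappa$, lemma \ref{compare} gives
$\ip{\Omega_{\kappa'}}{K_\kappa\Omega_{\kappa'}}\lesssim\kappa^2$, and we have seen
that $\ip{\Omega_{\kappa'}}{\Nn_{<\kappa}\Omega_{\kappa'}}\lesssim\kappa$. On states
without photons above $\Lambda$ we have
$1-\lvert\Omega_\kappa\rangle\langle\Omega_\kappa\rvert\le\Nn_{<\kappa}+2K_\kappa/\kappa$.
Hence $1-\abs{\ip{\Omega_\kappa}{\Omega_{\kappa'}}}^2\lesssim\kappa$. Letting
$\kappa'\to0$ proves the first bound in \eqref{close}.
\end{proof}

From now on $\kappa>0$, $K$ is the restriction of $K_\kappa$ to $\F_\kappa$, and
$Q:=1-\lvert\Omega_\kappa\rangle\langle\Omega_\kappa\rvert$. Negative powers of $K$
are taken on $Q\F_\kappa$.

\subsection{Localization of the cloud}

For $\mathbf k=(k_1,\dots,k_n)$ write $a(\mathbf k):=a(k_1)\cdots a(k_n)$. A
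$\kappa$-dependent vector $Z\in\F_\kappa$ is called \emph{localized} if, for every
$n\ge0$, the function $\mathbf k\mapsto a(\mathbf k)Z$ is smooth on $\R^{3n}$ and
\begin{equation}\label{loc}
\norm{\partial^\alpha a(\mathbf k)Z}\le C_{n,\alpha}\,\kappa^{-c_n-\abs\alpha},
\end{equation}
with $c_n$ independent of $\alpha$. These functions are supported in
$\kappa\le\abs{k_i}\le\Lambda$. Moments of $\Nn$ are integrals of further
annihilations. So \eqref{loc} remains true, with another $c_n$, if a power of $\Nn$
is inserted.

\begin{lemma}\label{localized}
The vector $\Omega_\kappa$ is localized. If $Z$ is localized, so are $v^aZ$ and
$K^{-1}QZ$.
\end{lemma}

\begin{proof}
Let $q:=\sum_ik_i$, and let $\mathbf k^{i}$, $\mathbf k^{ij}$ denote $\mathbf k$
with the indicated entries removed. We have
\begin{equation}\label{av}
a(\mathbf k)\,v=\Big(v-\frac qm\Big)a(\mathbf k)
-\frac em\sum_iG_\kappa(k_i)\,a(\mathbf k^i).
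\end{equation}
Since $\abs{\partial^\alpha G_\kappa}\lesssim\kappa^{-1/2-\abs\alpha}$ and
$\norm{vY}\lesssim\norm{(\Nn+1)Y}$ on $\F_\kappa$, the vector $v^aZ$ is localized.

Now let $KY=\xi$, where either $Y=\Omega_\kappa$ and $\xi=0$, or $Y=K^{-1}QZ$ and
$\xi=QZ$. We treat the first case first, so that $\xi$ is localized in both.
Iterating \eqref{pull} gives
\begin{align*}
a(\mathbf k)Y=R(\mathbf k)\Big[a(\mathbf k)\xi
&+e\sum_iG_\kappa(k_i)\cdot\Big(v-\frac qm\Big)a(\mathbf k^i)Y\\
&-\frac{e^2}m\sum_{i<j}G_\kappa(k_i)\cdot G_\kappa(k_j)\,a(\mathbf k^{ij})Y\Big],
\end{align*}
where $R(\mathbf k):=(K_\kappa(-q)+\sum_i\abs{k_i})^{-1}$. For
$\kappa/2\le\abs{k_i}\le2\Lambda$ we have
$\norm{(K+1)^{1/2}R(\mathbf k)}\lesssim\kappa^{-1}$. A derivative of
$R(\mathbf k)^{-1}$ is a multiple of $v$ plus a scalar, and for $\abs\beta\ge1$ the
scalar part of $\partial^\beta R(\mathbf k)^{-1}$ is $\Or(\kappa^{1-\abs\beta})$.
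Therefore
\[
\norm{(K+1)^{1/2}\partial^\alpha R(\mathbf k)}\lesssim\kappa^{-1-\abs\alpha}.
\]
Induction on $n$ now gives \eqref{loc} for $Y$, even with a factor $(K+1)^{1/2}$
inserted. This factor controls $v$ in the next step of the induction. The case
$n=0$ follows from the gap.
\end{proof}

\subsection{Expansion in the momentum}

We have $h_\kappa(P)=E_\kappa(0)+K+P\cdot v+P^2/2m$ on $\F_\kappa$. By \eqref{vel}
with $\lambda\to0$,
\begin{equation}\label{vOmega}
\ip{\Omega_\kappa}{v\Omega_\kappa}=0,\qquad\norm{K^{-1/2}v\Omega_\kappa}\lesssim1 .
\end{equation}
The Rayleigh--Schr\"odinger coefficients of $K+P\cdot v$ are homogeneous
polynomials $\Psi_n(P)$ and $\omega_n(P)$ of degree $n$. They are defined by
$\Psi_0=\Omega_\kappa$ and, for $n\ge1$, by $\Psi_n\perp\Omega_\kappa$ and
\begin{equation}\label{RS}
K\Psi_n+P\cdot v\,\Psi_{n-1}=\sum_{r=2}^n\omega_r\Psi_{n-r},\qquad
\omega_n=\ip{P\cdot v\,\Omega_\kappa}{\Psi_{n-1}} .
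\end{equation}
The $\omega_n$ are the Taylor coefficients of a simple isolated eigenvalue, which
is rotation invariant. Hence $\omega_3=0$ and
\begin{equation}\label{omega2}
\omega_2(P)=\frac{P^2}{2M_\kappa}-\frac{P^2}{2m}\le0
\end{equation}
for a bounded real number $1/M_\kappa$. In estimates, $\Psi_n$ and $\omega_n$ stand
for the values at a unit vector $P$. By polarization, the same estimates hold for
the coefficients of these polynomials.

The gap alone would give $\norm{\Psi_1}\lesssim\kappa^{-1/2}$ and
$\norm{K^{-1/2}Qv\Psi_1}\lesssim\kappa^{-1/2}$. The true size is logarithmic at
most.

\begin{lemma}\label{log}
$\norm{\Psi_1}\lesssim\ell$ and $\norm{K^{-1/2}Qv\Psi_1}\lesssim\ell^2$.
\end{lemma}

\begin{proof}
All vectors below belong to $\F_\kappa$ and are regular enough for \eqref{pull}, by
lemma \ref{localized}. We have $\kappa\le\abs k\le\Lambda$ throughout. If
$(K+\lambda)\psi=\xi$ with $\lambda\ge0$, and $\mu:=\abs k+\lambda$, then
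\eqref{pull} and \eqref{vel} give
\begin{equation}\label{step}
\norm{a(k)\psi}_{+\mu}\lesssim\norm{a(k)\xi}_{-\abs k}
+\abs k^{-1/2}\mu^{-1/2}\norm\psi_{+\mu}.
\end{equation}
In particular
\[
\norm{a(k)\psi}\lesssim\mu^{-1/2}\norm{a(k)\xi}_{-\abs k}
+\abs k^{-1}\norm\psi+\abs k^{-3/2}\norm{K^{1/2}\psi}.
\]
Let $\psi\perp\Omega_\kappa$. We square, integrate over $\abs k<\rho$ and insert
the result in \eqref{poincare}. The middle term contributes $C\rho^{1/2}\norm\psi$,
and is absorbed by the left-hand side if we fix $\rho$ small enough. The last term
contributes $C\ell^{1/2}\norm{K^{1/2}\psi}$, and
$\norm{K^{1/2}\psi}^2\le\norm\xi\norm\psi$. We obtain, for $\xi\perp\Omega_\kappa$,
\begin{equation}\label{resolvent}
\norm{(K+\lambda)^{-1}\xi}^2\lesssim\ell^2\norm\xi^2
+\int\frac{\norm{a(k)\xi}_{-\abs k}^2}{\abs k+\lambda}\,dk .
\end{equation}
Moreover, \eqref{av} and \eqref{vel} give
\begin{equation}\label{avbound}
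\norm{a(k)v\phi}_{-\abs k}\lesssim
\abs k^{-1/2}\norm{a(k)\phi}_{+\abs k}+\abs k^{-1}\norm\phi .
\end{equation}

We apply these bounds twice. By \eqref{step} with $\xi=0$ and $\lambda=0$ we have
$\norm{a(k)\Omega_\kappa}_{+\abs k}\lesssim\abs k^{-1/2}$. Hence
$\norm{a(k)v\Omega_\kappa}_{-\abs k}\lesssim\abs k^{-1}$. Since
$\Psi_1=-K^{-1}P\cdot v\,\Omega_\kappa$, the bound \eqref{resolvent} with
$\lambda=0$ gives $\norm{\Psi_1}\lesssim\ell$.

Next, $\norm{K^{1/2}\Psi_1}\lesssim1$ by \eqref{vOmega}, so \eqref{step} gives
$\norm{a(k)\Psi_1}_{+\abs k}\lesssim\ell\abs k^{-1}$. Let
\[
\xi:=Qv^a\Psi_1=v^a\Psi_1-\ip{v^a\Omega_\kappa}{\Psi_1}\Omega_\kappa .
\]
Then $\norm\xi\lesssim\ell$. The scalar product is bounded by \eqref{vOmega}, and
$\norm{a(k)\Omega_\kappa}_{-\abs k}\lesssim\abs k^{-3/2}$. Together with
\eqref{avbound} this shows $\norm{a(k)\xi}_{-\abs k}\lesssim\ell\abs k^{-3/2}$.
Therefore
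\[
\norm{(K+\lambda)^{-1}\xi}^2\lesssim\ell^4+\frac{\ell^3}{\kappa+\lambda}.
\]
We use this for $\lambda\le1$, and the trivial bound $\lambda^{-2}\norm\xi^2$ for
$\lambda\ge1$, in the identity
\[
\norm{K^{-1/2}\xi}^2=\int_0^\infty\norm{(K+\lambda)^{-1}\xi}^2d\lambda .
\]
The result is $\Or(\ell^4)$.
\end{proof}

\begin{proposition}\label{expansion}
For every $0<\delta<1$ there is $n_0$ such that $Z(P):=\sum_{n\le n_0}\Psi_n(P)$
has localized coefficients and satisfies
\begin{equation}\label{quasi}
\big(K+P\cdot v-\omega_2(P)\big)Z(P)=Y(P).
\end{equation}
Here $Y$ is a polynomial with homogeneous parts $Y_n$, and for
$0<\eps^2\le\kappa^{1+\delta}$
\begin{equation}\label{sizes}
\eps^n\norm{Y_n}\lesssim\kappa^2,\qquad
\eps^{n-1}\norm{(K+1)^{1/2}\Psi_n}\preceq1\quad(1\le n\le n_0).
\end{equation}
\end{proposition}

\begin{proof}
We first show by induction that
\begin{equation}\label{induct}
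\begin{gathered}
\norm{\Psi_n}\preceq\kappa^{-(n-1)/2}\quad(n\ge1),\\
\norm{K^{1/2}\Psi_n}+\abs{\omega_n}\preceq\kappa^{-(n-2)/2}\quad(n\ge2).
\end{gathered}
\end{equation}
For $n\le2$ this follows from lemma \ref{log}, \eqref{vOmega} and the gap, because
$\Psi_2=-K^{-1}QP\cdot v\Psi_1$. On $Q\F_\kappa$, \eqref{vel} with $\lambda=\kappa$
and the gap give $\norm{K^{-1/2}QvQK^{-1/2}}\lesssim\kappa^{-1/2}$. So for $n\ge3$,
\eqref{RS} yields
\[
\norm{K^{1/2}\Psi_n}\lesssim\kappa^{-1/2}\Big(\norm{K^{1/2}\Psi_{n-1}}
+\sum_{r=2}^{n-1}\abs{\omega_r}\norm{\Psi_{n-r}}\Big)\preceq\kappa^{-(n-2)/2}.
\]
The other two bounds follow from
$\norm{\Psi_n}\lesssim\kappa^{-1/2}\norm{K^{1/2}\Psi_n}$ and
$\abs{\omega_n}\lesssim\norm{K^{1/2}\Psi_{n-1}}$.

For $n\ge4$ the bound on $\omega_n$ improves. Since
$\omega_n=-\ip{\Psi_1}{K\Psi_{n-1}}$, we get from \eqref{RS}
\[
\omega_n=\ip{QP\cdot v\Psi_1}{\Psi_{n-2}}
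-\sum_{r=2}^{n-2}\omega_r\ip{\Psi_1}{\Psi_{n-1-r}} .
\]
Lemma \ref{log} and \eqref{induct} show that
$\abs{\omega_n}\preceq\kappa^{-(n-4)/2}$.

The second bound in \eqref{sizes} follows from \eqref{induct}. Summing \eqref{RS}
gives \eqref{quasi} with
\[
Y=\sum_{r\ge4,\ r+n\le n_0}\omega_r\Psi_n+P\cdot v\,\Psi_{n_0}
-\omega_2\,(\Psi_{n_0-1}+\Psi_{n_0}).
\]
For $\abs P=\eps$ each term of the sum is $\preceq\eps^4\le\kappa^{2+2\delta}$. The
remaining terms are $\preceq\eps^2\kappa^{\delta(n_0-2)/2}$, which is smaller than
$\kappa^3$ for large $n_0$. The coefficients of $Z$ are localized by lemma
\ref{localized}.
\end{proof}

\begin{proposition}\label{mass}
There is $M\in[m,\infty)$ such that, for every $0<\delta<1$,
\[
\abs{M_\kappa^{-1}-M^{-1}}\lesssim\kappa^{1-\delta},\qquad
E(P)=E(0)+\frac{P^2}{2M}+\Or\big(\abs P^{4/(1+\delta)}\big).
\]
\end{proposition}

\begin{proof}
Let $P^2\le\kappa^{1+\delta}$. By \eqref{vel} and the gap, the form $K+P\cdot v$ is
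at least $\kappa/4$ on $Q\F_\kappa$. So this operator has at most one spectral
point below $\kappa/4$. Since $\norm{Z(P)}\ge1$, proposition \ref{expansion} shows
that there is a spectral point within $\Or(\kappa^2)$ of $\omega_2(P)$, and this
must be the lowest one. Lemmas \ref{velocity} and \ref{compare} then give
\[
E(P)-E(0)=\frac{P^2}{2M_\kappa}+\Or(\kappa^2).
\]
We compare this formula for $\kappa$ and for $\kappa'\in[\kappa/2,\kappa]$ at
$P^2=(\kappa/2)^{1+\delta}$, and find
$\abs{M_\kappa^{-1}-M_{\kappa'}^{-1}}\lesssim\kappa^{1-\delta}$. A dyadic sum gives
the limit $M^{-1}\le m^{-1}$ and the rate. The choice $\kappa^{1+\delta}=P^2$ gives
the expansion of $E$. That $M^{-1}>0$ is proved in appendix \ref{finite}.
\end{proof}

\section{Construction of the dressing operator}\label{dressing}

We return to $N$ particles and construct a refinement $W$ of $J$ which intertwines
$H-\Es$ and $\Heff$ up to an error of order $L^{-2}$, apart from a small power of
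$L$. Objects of section \ref{single} which belong to the $j$th particle carry an
index $j$. We fix $0<\delta<1/2$ and put
\[
\kappa:=L^{-1+\delta},\qquad\eps:=L^{-1/2},\qquad\text{so that}\qquad
\kappa\le\eps,\quad\eps^2\le\kappa^{1+\delta}.
\]

\subsection{The formal procedure}

If the clouds of the hard photons do not overlap, it should not matter whether
different particles use the same hard field. We therefore introduce the auxiliary
space
\[
L^2(\R^{3N})\otimes\F^{(0)}\otimes\F^{(1)}\otimes\dots\otimes\F^{(N)},
\]
where each $\F^{(j)}$ is a copy of $\F$. The factor $\F^{(0)}$ holds the soft
photons, which are common to all particles. The factor $\F^{(j)}$ holds the hard
photons of particle $j$, in the frame attached to that particle, and $K_j$, $v_j$
act on it. With
\[
\zeta^{\mathrm s}(k):=\big(1-\zeta(\abs k/\kappa)^2\big)^{1/2},\qquad
G^{\mathrm s}:=\zeta^{\mathrm s}G,
\]
we define $\As(x):=a(\tau_xG^{\mathrm s})+a^*(\tau_xG^{\mathrm s})$ on $\F^{(0)}$,
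and
\[
\pi_j:=p_j-e_j\As(x_j),\qquad D_j':=\pi_j+m_jv_j .
\]
The auxiliary Hamiltonian is
\begin{align*}
H'&:=\sum_{j=1}^N\frac{D_j'^{\,2}}{2m_j}+\sum_{j=0}^N\Hf^{(j)}+V_L\\
&\phantom{:}=\sum_{j=1}^N\Big(E_{j,\kappa}(0)+K_j+\pi_j\cdot v_j
+\frac{\pi_j^2}{2m_j}\Big)+\Hf^{(0)}+V_L .
\end{align*}
If the components of $\pi_j$ were numbers, proposition \ref{expansion} would
replace the bracket by $E_{j,\kappa}(0)+\pi_j^2/2M_{j,\kappa}$. This leads to
\[
H_1:=\sum_{j=1}^N\frac{\pi_j^2}{2M_{j,\kappa}}+\Hf^{(0)}+V_L,
\]
a Pauli-Fierz Hamiltonian with renormalized masses and ultraviolet cutoff
$2\kappa$. Its coupling is weak, and one step of perturbation theory reduces it to
$\Heff$. It then remains to merge the $N+1$ fields into one.

\subsection{Rigorous definition}

A function $u$ on $\R^{3N}$ with values in $\F^{(0)}$ is called \emph{admissible}
if it has the following three properties. It is supported in $\{d\ge L\}$. It
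contains at most $\nu$ photons, for some $\nu$ independent of $L$, all with
$\abs k\le2\kappa$. Finally, all the norms
\[
\norm u_{(s)}:=\sum_{\abs\alpha\le s}\eps^{-\abs\alpha}\norm{\partial_x^\alpha u}
\]
are finite. We use the same norms when the values lie in the tensor product of
$\F^{(0)}$ with some of the other factors. A scalar function is identified with its
product with the vacuum of $\F^{(0)}$.

We say that an operator $B$ is $\Or(\gamma)$ if for all $s$ and $\nu$ there is $s'$
such that $\norm{Bu}_{(s)}\preceq\gamma\norm u_{(s')}$ for admissible $u$. This
notation hides powers of $\log L$. The operators below which act on $x$ and
$\F^{(0)}$ preserve admissibility, so orders multiply.

If $f$ is supported in $\abs k\le2\kappa$, then $a(\tau_{x_j}f)$ and
$a^*(\tau_{x_j}f)$ are $\Or(\norm f)$, because each derivative in $x$ produces a
factor $\abs k\le2\eps$. On $\{d\ge L\}$ we have
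$\abs{\partial^\alpha V_L}\lesssim L^{-1-\abs\alpha}$. Consequently
\begin{gather*}
p_j,\ \pi_j=\Or(\eps),\qquad\As=\Or(\kappa),\qquad\nabla V_L=\Or(\eps^4),\\
\nabla\As,\ [\Hf^{(0)},\As]=\Or(\kappa^2).
\end{gather*}
The fields $\As(x)$ commute with each other, since $G^{\mathrm s}$ is real and
even. Hence $\pi_j$ commutes with $\pi_l$ for $j\ne l$, and
\begin{equation}\label{comm}
[\pi_j^a,\pi_j^b]=\Or(\kappa^2),\qquad[H_1,\pi_j^a]=\Or(\kappa^2).
\end{equation}

\medskip\noindent\emph{The hard photons.} Let $\mathscr U_j:=Z_j(\pi_j)$, where
$Z_j$ is the polynomial of proposition \ref{expansion} and each monomial is ordered
symmetrically. This operator acts on $x$ and $\F^{(0)}$ and adds the tensor factor
$\F^{(j)}$. Put $\mathscr U:=\mathscr U_1\cdots\mathscr U_N$; the order of the
factors is irrelevant. By \eqref{sizes},
\begin{equation}\label{Usize}
\mathscr Uu=u\otimes\Omega_{1,\kappa}\otimes\dots\otimes\Omega_{N,\kappa}+\Or(\eps)u .
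\end{equation}

\begin{lemma}\label{hard}
$(H'-\Es)\,\mathscr U=\mathscr UH_1+\Or(\kappa^2)$.
\end{lemma}

\begin{proof}
We substitute $\pi_j$ for $P$ in \eqref{quasi}. By \eqref{sizes},
$Y_j(\pi_j)=\Or(\kappa^2)$. The products $\pi_j\cdot v_j\,\Psi_{j,n}(\pi_j)$ and
$\omega_{j,2}(\pi_j)\Psi_{j,n}(\pi_j)$ differ from their symmetrically ordered
versions by terms in which two factors $\pi_j$ are replaced by a commutator. Such
terms occur only for $n\ge1$. By \eqref{comm} and \eqref{sizes} they are
\[
\Or\big(\kappa^2\eps^{n-1}\norm{v_j\Psi_{j,n}}\big)
+\Or\big(\kappa^2\eps^n\norm{\Psi_{j,n}}\big)=\Or(\kappa^2).
\]
Thus $(K_j+\pi_j\cdot v_j)\mathscr U_j=\omega_{j,2}(\pi_j)\mathscr U_j+\Or(\kappa^2)$.
The other factors of $\mathscr U$ are $\Or(1)$. We sum over $j$, use
\eqref{omega2}, and note that $E_{j,\kappa}(0)-E_j(0)=\Or(\kappa^2)$ by lemma
\ref{compare}. This gives $(H'-\Es)\mathscr U=H_1\mathscr U+\Or(\kappa^2)$. Finally,
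by \eqref{comm} and \eqref{sizes},
\[
[H_1,\Psi_{j,n}(\pi_j)]=\Or\big(\kappa^2\eps^{n-1}\norm{\Psi_{j,n}}\big)=\Or(\kappa^2).
\qedhere
\]
\end{proof}

\noindent\emph{The soft photons.} As in \cite{TeTe,Ten}, we use a first order
dressing with an auxiliary infrared cutoff which is a power of the small parameter.
Let
\[
f:=\id_{\abs k\ge\kappa^2}\,\frac{G^{\mathrm s}}{\abs k},\qquad
T:=\sum_{j=1}^N\frac{e_j}{M_j}\,a^*(\tau_{x_j}f)\cdot p_j .
\]
Since $\norm f^2\lesssim\ell$, we have $T=\Or(\eps)$.

\begin{lemma}\label{soft}
On scalar admissible functions, $H_1(1+T)=(1+T)\Heff+\Or(\kappa^2)$.
\end{lemma}

\begin{proof}
By proposition \ref{mass}, replacing $M_{j,\kappa}$ by $M_j$ in $H_1$ costs
$\Or(\kappa^{1-\delta}\eps^2)=\Or(\kappa^2)$. Also $(\As)^2=\Or(\kappa^2)$. So, with
$I:=\sum_j(e_j/M_j)\As(x_j)\cdot p_j$,
\[
H_1(1+T)\phi-(1+T)\Heff\phi
=(\Hf^{(0)}T-I)\phi+[\Heff,T]\phi-IT\phi+\Or(\kappa^2)\phi .
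\]
In the first term only the modes $\abs k<\kappa^2$ survive, and they contribute
$\Or(\kappa^2\eps)$. Since $\norm{\,\abs kf}\lesssim\kappa$, the commutator of $T$
with the kinetic energy is $\Or(\kappa\eps^2)$. Its commutator with $V_L$ is
$\Or(\eps^4)$, and $IT=\Or(\kappa\eps^2)$. All these terms are $\Or(\kappa^2)$.
\end{proof}

\noindent\emph{Merging the fields.} Let
$\zeta^{\mathrm h}(k):=\zeta(\abs k/\kappa)\id_{\abs k\le\Lambda}$. For $d(x)\ge L$
we define
\[
\iota_x:\hh^{\oplus(N+1)}\to\hh,\qquad
\iota_x(f_0,\dots,f_N):=\zeta^{\mathrm s}f_0+\zeta^{\mathrm h}\jmath_x(f_1,\dots,f_N).
\]
This is a contraction, because $(\zeta^{\mathrm s})^2+(\zeta^{\mathrm h})^2\le1$.
It is smooth in $x$ in the operator norm, with bounded derivatives, and its range
is supported in $\abs k\le\Lambda$. We write $\Gamma(\iota)$ for the operator which
acts as $\Gamma(\iota_x)$ at the point $x$.

We write $\Or(L^{-\infty})$ for a quantity which is $\Or(L^{-n})$ for every $n$.
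Let $Z$ be localized, and let $g(k)$ be one of the functions $a(k)Z$, $k^aa(k)Z$,
$\abs ka(k)Z$. We have $1-\theta_L\lesssim(\abs y/L)^{2n}$ for every $n$, and
$\kappa L=L^\delta$. So \eqref{loc} gives
\begin{equation}\label{tail}
\norm{(\Nn+1)^{1/2}(1-\theta_L)g}=\Or(L^{-\infty}),\qquad
\norm{(1-\theta_L)G_\kappa}=\Or(L^{-\infty}).
\end{equation}

\begin{lemma}\label{merge}
Let $\Phi=u\otimes Z^{(1)}\otimes\dots\otimes Z^{(N)}$, with $u$ admissible and each
$Z^{(j)}$ localized. Then $\Gamma(\iota)\Phi\in D(H)$ and, for some fixed $s$,
\[
\norm{H\Gamma(\iota)\Phi-\Gamma(\iota)H'\Phi}=\Or(L^{-\infty})\norm u_{(s)} .
\]
\end{lemma}

\begin{proof}
Each derivative of $\Gamma(\iota_x)$ costs a factor $\Nn$. The operators $A(x)$ and
$\Hf$ are bounded by powers of $\Nn+1$ on the range of $\Gamma(\iota)$. Hence
$\Gamma(\iota)\Phi\in D(H)$. Moreover, any fixed product of the operators
$D_l:=p_l-e_lA(x_l)$, applied to $\Gamma(\iota)\Phi$, has norm at most
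$L^C\norm u_{(s)}$ for some $C$ and $s$. By lemma \ref{localized}, $D_l'\Phi$ is a
finite sum of vectors of the same type as $\Phi$. We now compare the terms of $H$
and $H'$.

The potential $V_\varphi$ is generated by a radial Schwartz density of total charge
one. By Newton's theorem, the potentials in $H$ and $H'$ differ by
$\Or(L^{-\infty})$ on $\{d\ge L\}$.

For the field energy we have
\[
\Hf\Gamma(\iota)-\Gamma(\iota)\sum_{j=0}^N\Hf^{(j)}
=\dG\big(\iota,\abs k\iota-\iota\abs k\big).
\]
The operator $\abs k\iota-\iota\abs k$ vanishes on the summand $0$. On the summand
$j\geq1$ it equals
\begin{equation}\label{r}
\zeta^{\mathrm h}P_\perp\tau_{x_j}\big((1-\theta_L)\abs k-\abs k(1-\theta_L)\big).
\end{equation}
By \eqref{gamma2} and \eqref{tail} this term is $\Or(L^{-\infty})$ on $\Phi$.

The field contained in $D_l'$ has the coupling function
$G_l':=(\tau_{x_l}G^{\mathrm s},0,\dots,G_\kappa,\dots,0)$, with $G_\kappa$ in the
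summand $l$. By \eqref{gamma1}, the operator
$\mathcal R_l:=D_l\Gamma(\iota)-\Gamma(\iota)D_l'$ is
\[
\mathcal R_l=\dG(\iota,r_l)-e_l\,a^*(\tau_{x_l}G-\iota G_l')\,\Gamma(\iota)
-e_l\,\Gamma(\iota)\,a(\iota^*\tau_{x_l}G-G_l').
\]
Here $r_l$ acts only on the summand $l$, where it equals
\[
\zeta^{\mathrm h}P_\perp\tau_{x_l}\big(k(1-\theta_L)-(1-\theta_L)k\big).
\]
It is estimated like \eqref{r}. Since
$(\zeta^{\mathrm s})^2G+\zeta^{\mathrm h}G_\kappa=G$, we have
\[
\tau_{x_l}G-\iota G_l'=\zeta^{\mathrm h}P_\perp\tau_{x_l}(1-\theta_L)G_\kappa .
\]
The component $0$ of $\iota^*\tau_{x_l}G-G_l'$ vanishes, the component $l$ is
$-P_\perp(1-\theta_L)G_\kappa$, and the component $j\ne0,l$ is
$P_\perp\theta_L\tau_{x_l-x_j}G_\kappa$. The last one has norm at most
$\norm{(1-\theta_L)G_\kappa}$, because $\abs{x_l-x_j}\ge L$. By \eqref{tail} we
conclude that $\mathcal R_l\Phi$ and $\mathcal R_lD_l'\Phi$ are $\Or(L^{-\infty})$.

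Finally,
$D_l^2\Gamma(\iota)-\Gamma(\iota)D_l'^{\,2}=D_l\cdot\mathcal R_l+\mathcal R_l\cdot D_l'$,
and
\[
\norm{D_l^a\mathcal R_l^a\Phi}^2\le
\norm{\mathcal R_l^a\Phi}\,\norm{(D_l^a)^2\mathcal R_l^a\Phi}.
\]
The second factor is polynomially bounded by the first paragraph of the proof. So
this term is $\Or(L^{-\infty})$ too.
\end{proof}

The dressing operator is defined on scalar admissible functions by
\[
W:=\Gamma(\iota)\,\mathscr U\,(1+T).
\]

\begin{proposition}\label{W}
There is $s$ such that, for all scalar admissible $\phi$,
\begin{align}
\norm{(H-\Es)W\phi-W\Heff\phi}&\preceq\kappa^2\norm\phi_{(s)},\label{W1}\\
\norm{W\phi-\phi\,\Xi}&\preceq\kappa^{1/2}\norm\phi_{(s)}.\label{W2}
\end{align}
Moreover, $1-\norm{\Xi(x)}\lesssim\kappa^{1/2}$ if $d(x)\ge L$.
\end{proposition}

\begin{proof}
The vector $\mathscr U(1+T)\phi$ is a finite sum of vectors of the type considered
in lemma \ref{merge}. Since $\Gamma(\iota)$ is a contraction, lemmas \ref{merge},
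\ref{hard} and \ref{soft} give \eqref{W1}.

Let $\Omega':=\Omega_{1,\kappa}\otimes\dots\otimes\Omega_{N,\kappa}$ and
$\Xi_\kappa(x):=\Gamma(\jmath_x)\Omega'$. By \eqref{close},
$\norm{\Xi_\kappa(x)-\Xi(x)}\lesssim\kappa^{1/2}$. By \eqref{Usize} and
$T=\Or(\eps)$, the vector $W\phi$ equals
$\phi\,\Gamma(\zeta^{\mathrm h})\Xi_\kappa$ up to $\Or(\eps)\phi$, and
$\eps\le\kappa^{1/2}$.

Let $g_j(k)$ be the result of applying $a(k)$ to the $j$th factor of $\Omega'$, and
$g=(g_1,\dots,g_N)$. By \eqref{tail},
\[
\jmath_xg=\sum_j\tau_{x_j}g_j+\Or(L^{-\infty})
=\sum_j\tau_{x_j}\theta_Lg_j+\Or(L^{-\infty}).
\]
The first expression, together with \eqref{gamma1}, \eqref{gamma3} and
\eqref{close}, gives
\[
\norm{(1-\Gamma(\zeta^{\mathrm h}))\Xi_\kappa(x)}^2
\le\norm{(1-\zeta^{\mathrm h})^{1/2}\jmath_xg}^2\lesssim\kappa .
\]
This proves \eqref{W2}. The terms of the second expression are mutually orthogonal,
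so \eqref{gamma3} gives
\[
1-\norm{\Xi_\kappa(x)}^2\le\ip{\Omega'}{\dG(1-\jmath_x^*\jmath_x)\Omega'}
=\norm g^2-\norm{\jmath_xg}^2=\Or(L^{-\infty}).\qedhere
\]
\end{proof}

\section{The effective dynamics}\label{effective}

In the variables $q=x/L$ the effective Hamiltonian takes the semiclassical form
\[
L\Heff=\mathsf H:=-\sum_{j=1}^N\frac{\eps^2}{2M_j}\Delta_{q_j}+V_1(q),
\]
and $\eps^{-1}\nabla_x=\eps\nabla_q$. Let $\eta(q)$ be smooth and bounded, with
bounded derivatives, and supported in $\{d\ge c\}$ for some $c>0$. Then
\begin{equation}\label{elliptic}
\norm{\eta(\cdot/L)\psi}_{(s)}\lesssim\norm\psi_s .
\end{equation}
This is interior elliptic regularity. Indeed, the kinetic part of $\mathsf H$
applied to $\eta\psi$ equals $\eta\mathsf H\psi-\eta V_1\psi$ plus terms of first
order in $\eps\nabla_q$ supported in $\operatorname{supp}\eta$. All derivatives of
$V_1$ are bounded on $\{d\ge c/2\}$, and one argues by induction on $s$ with a
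sequence of cutoffs. Here we use that the masses $M_j$ are finite.

\begin{proof}[Proof of theorem \ref{main}]
The bound on $\norm{\Xi(x)}$ is part of proposition \ref{W}. By density we may
assume that $\psi$ is in the domain of all powers of $\Heff$. The functions
$\phi_t:=\chi_L\psi_t$ and $b_t:=[\Heff,\chi_L]\psi_t$ are admissible, and
$\I\partial_t\phi_t=\Heff\phi_t-b_t$. The norms $\norm{\psi_t}_n$ are conserved. So
by \eqref{elliptic}, for $n$ large enough and all $t$,
\[
\norm{\phi_t}_{(s)}\lesssim\norm\psi_n,\qquad
\norm{b_t}_{(s)}\lesssim\eps^3\norm\psi_n .
\]
Since $\nabla\chi_L$ is supported in $S_L$, we also have
\[
\norm{b_t}\lesssim L^{-1}\norm{\nabla\psi_t}_{L^2(S_L)}+L^{-2}\norm\psi .
\]
Now
\[
\big(\I\partial_t-(H-\Es)\big)W\phi_t
=-\big((H-\Es)W-W\Heff\big)\phi_t-Wb_t .
\]
By \eqref{W1} the first term is $\preceq\kappa^2\norm\psi_n$. By \eqref{W2},
$\norm{Wb_t}-\norm{b_t}\preceq\kappa^{1/2}\eps^3\norm\psi_n\le\kappa^2\norm\psi_n$.
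Duhamel's formula gives, for some constant $C$,
\[
\norm{\E^{-\I t(H-\Es)}W\phi_0-W\phi_t}\le
C\ell^C\kappa^2\abs t\,\norm\psi_n
+\frac CL\bigg\lvert\int_0^t\norm{\nabla\psi_{t'}}_{L^2(S_L)}\,dt'\bigg\rvert .
\]
Finally $\phi_t\,\Xi=J\psi_t$. So, by \eqref{W2}, we can replace $W\phi_0$ by
$J\psi$ and $W\phi_t$ by $J\psi_t$, with an error $\preceq\kappa^{1/2}\norm\psi_n$.
This is \eqref{mainbound} with $3\delta$ in place of $\delta$, and $\delta$ was
arbitrary.
\end{proof}

\begin{corollary}\label{like}
Suppose that $e_je_l>0$ for all $j\ne l$, and let
$\mathcal E<\inf U+\min_{j<l}e_je_l/8\pi$. For every $\delta>0$, large $L$, all $t$
and all normalized $\psi$ in the spectral subspace $\{\Heff\le\mathcal E/L\}$,
\[
\norm{\E^{-\I t(H-\Es)}J\psi-J\psi_t}\lesssim L^\delta\big(L^{-1/2}+L^{-2}\abs t\big),
\qquad1-\norm{J\psi_t}\lesssim L^{-1/2+\delta}.
\]
\end{corollary}

\begin{proof}
Adding a constant, we may assume $\inf U=0$ and $\mathcal E>0$. Then $V_1\ge0$ and
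$\norm\psi_n\lesssim1$. Choose $\gamma>0$ such that $V_1\ge\mathcal E+\gamma$ on
$\{d\le2+\gamma\}$. Let $\eta(q)$ be a smooth cutoff with bounded derivatives,
equal to $1$ on $\{d\le2\}$ and supported in $\{d\le2+\gamma\}$. Put
$\Pi:=\id(\mathsf H\le\mathcal E)$ and
\[
\tilde{\mathsf H}:=\mathsf H+(\mathcal E+\gamma)\id_{d>2+\gamma}\ \ge\ \mathcal E+\gamma .
\]
Then $\tilde{\mathsf H}\eta\Pi=\eta\Pi\mathsf H+[\mathsf H,\eta]\Pi$. The last term
has norm $\Or(\eps)$, because $\eps\nabla_q\Pi$ is bounded. Iteration gives the
geometrically convergent series
\[
\tilde{\mathsf H}\eta\Pi=\sum_{n\ge0}\tilde{\mathsf H}^{-n}[\mathsf H,\eta]\,
\mathsf H^n\Pi .
\]
Hence $\eta\Pi$ and $\eps\nabla_q\eta\Pi$ have norm $\Or(\eps)$. In the original
variables this says that $\norm{(1-\chi_L)\psi_t}\lesssim L^{-1/2}$ and
$\norm{\nabla\psi_t}_{L^2(S_L)}\lesssim L^{-1}$ for all $t$. Now apply theorem
\ref{main}.
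\end{proof}

\begin{remark}
The condition on $\mathcal E$ only fixes the unit of length. If we replace $L$ by
$rL$ and $U$ by $rU(r\,\cdot)$, the operators $H$ and $\Heff$ are unchanged and
$\mathcal E$ becomes $r\mathcal E$. For any given $\mathcal E$ the condition then
holds when $r$ is small. In the same way, the lower bound on the distances in the
next corollary can be arranged for every collision-free trajectory.
\end{remark}

\begin{corollary}\label{newton}
Let the charges have arbitrary signs. Let $q(\tau)$, $0\le\tau\le\tau_0$, solve
$M_j\ddot q_j=-\nabla_{q_j}V_1(q)$, with $d(q(\tau))>2$. For a normalized
$f\in C_0^\infty(\R^{3N})$ put
\[
\psi(x):=L^{-9N/8}f\Big(\frac{x-Lq(0)}{L^{3/4}}\Big)
\exp\Big(\I L^{-1/2}\sum_jM_j\dot q_j(0)\cdot x_j\Big).
\]
Then $\norm{J\psi}\to1$ as $L\to\infty$, and for every $\tau\in[0,\tau_0]$ and
$\gamma>0$,
\[
\big\lVert\id\big(\abs{x-Lq(\tau)}>\gamma L\big)\,
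\E^{-\I L^{3/2}\tau H}J\psi\big\rVert\to0 .
\]
\end{corollary}

\begin{proof}
In the variables $q$, the function $\psi$ is a wave packet of width $\eps^{1/2}$,
and $\norm\psi_n\lesssim1$. For $t=L^{3/2}\tau$ we have
$\psi_t=\E^{-\I\tau\mathsf H/\eps}\psi$. By Hepp's theorem \cite{He}, the position
distribution of such a packet converges to the point mass at $q(\tau)$. That
theorem applies because $V_1$ is smooth near the trajectory and square integrable
against a Gaussian.

Let $\eta(q)$ be a cutoff as in \eqref{elliptic}, equal to $1$ on $\{1\le d\le2\}$
and to $0$ near the trajectory. Then $\norm{\eta\psi_t}\to0$, and
\[
\norm{\eps\nabla_q(\eta\psi_t)}^2\le\norm{\eta\psi_t}\,
\norm{\eps^2\Delta_q(\eta\psi_t)}\to0
\]
by \eqref{elliptic}. The last term of \eqref{mainbound} is at most
$C\int_0^{\tau_0}\norm{\eps\nabla_q(\eta\psi_{L^{3/2}\tau})}\,d\tau$, which tends to
zero by dominated convergence. So the whole right-hand side of \eqref{mainbound}
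tends to zero. The claim follows from $\norm{(J\psi_t)(x)}\le\abs{\psi_t(x)}$ and
the bound on $\norm{\Xi(x)}$.
\end{proof}

\appendix
\section{Finiteness of the renormalized mass}\label{finite}

We complete the proof of proposition \ref{mass} by showing that
\[
\Delta(P):=E(P)-E(0)\le\frac{P^2}{2M}\qquad\text{for all }P .
\]
For the Fr\"ohlich polaron this inequality was proved by Polzer \cite{Po}, by a
different method. It implies $M^{-1}>0$, because $E(P)\to\infty$ as
$\abs P\to\infty$. Indeed, the identity $P=mw_0(P)+\Pf+eA(0)$ shows that
$\abs P\lesssim1+\ip\psi{h(P)\psi}$ for normalized $\psi$.

Fix $s>0$ and let $S(P):=\E^{-s(h(P)-E(0))}$, in the representation of (H4). Take a
simple function $f=\sum_i\rho_i\E^{\I\vartheta_i}\id_{B_i}$, with $\rho_i\ge0$ and
disjoint sets $B_i$. For $n\in\mathbb N$ put
$f_n:=\sum_i\rho_i\E^{\I n\vartheta_i}\id_{B_i}$, and let
$c_{ij}:=\E^{sE(0)}\ip{\id_{B_i}}{T_b\id_{B_j}}\ge0$. By (H4),
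\begin{align*}
\norm f^2-\ip{f_n}{S(nP)f_n}
&=\Big(\norm f^2-\ip{\abs f}{S(0)\abs f}\Big)\\
&\quad+\mathbb E\sum_{i,j}c_{ij}\rho_i\rho_j
\Big(1-\cos n(P\cdot b+\vartheta_j-\vartheta_i)\Big).
\end{align*}
The first bracket is nonnegative, and $1-\cos n\alpha\le n^2(1-\cos\alpha)$. So the
left-hand side is at most $n^2$ times its value for $n=1$. It is also at least
$(1-\E^{-s\Delta(nP)})\norm f^2$. Simple functions are dense, and taking the
infimum over normalized $f$ gives
\[
1-\E^{-s\Delta(nP)}\le n^2\big(1-\E^{-s\Delta(P)}\big).
\]
Letting $s\to0$ we find $\Delta(nP)\le n^2\Delta(P)$. Therefore
$\Delta(P)\le n^2\Delta(P/n)$. By the expansion of $E$ in proposition \ref{mass},
the right-hand side tends to $P^2/2M$ as $n\to\infty$.

\begin{thebibliography}{BCFFS}

\bibitem[BCFFS]{BCFFS} V. Bach, T. Chen, J. Faupin, J. Fr\"ohlich, I. M. Sigal,
Effective dynamics of an electron coupled to an external potential in
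non-relativistic QED, Ann. Henri Poincar\'e 14 (2013), 1573--1597.

\bibitem[BCFS]{BCFS} V. Bach, T. Chen, J. Fr\"ohlich, I. M. Sigal, The renormalized
electron mass in non-relativistic quantum electrodynamics, J. Funct. Anal. 243
(2007), 426--535.

\bibitem[CaMi]{CaMi} E. C\'ardenas, D. Mitrouskas, The renormalized Nelson model in
the weak coupling limit, arXiv:2412.01670.

\bibitem[Da]{Da} E. B. Davies, Particle-boson interactions and the weak coupling
limit, J. Math. Phys. 20 (1979), 345--351.

\bibitem[DeGe]{DeGe} J. Derezi\'nski, C. G\'erard, Asymptotic completeness in
quantum field theory. Massive Pauli-Fierz Hamiltonians, Rev. Math. Phys. 11 (1999),
383--450.

\bibitem[DyPi]{DyPi} W. Dybalski, A. Pizzo, Coulomb scattering in the massless
Nelson model I. Foundations of two-electron scattering, arXiv:1302.5001.

\bibitem[FrPi]{FrPi} J. Fr\"ohlich, A. Pizzo, Renormalized electron mass in
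nonrelativistic QED, Commun. Math. Phys. 294 (2010), 439--470.

\bibitem[Fu]{Fu} S. Futakuchi, The effective mass of the Pauli-Fierz electron: a
cutoff-independent lower bound and the breakdown of mass renormalization,
arXiv:2610.34125.

\bibitem[GLL]{GLL} M. Griesemer, E. H. Lieb, M. Loss, Ground states in
non-relativistic quantum electrodynamics, Invent. Math. 145 (2001), 557--595.

\bibitem[HaHe]{HaHe} D. Hasler, I. Herbst, Absence of ground states for a class of
translation invariant models of non-relativistic QED, Commun. Math. Phys. 279
(2008), 769--787.

\bibitem[HaSi]{HaSi} D. Hasler, O. Siebert, Ground states for translationally
invariant Pauli-Fierz models at zero momentum, arXiv:2007.01250.

\bibitem[He]{He} K. Hepp, The classical limit for quantum mechanical correlation
functions, Commun. Math. Phys. 35 (1974), 265--277.

\bibitem[Hi1]{Hi1} F. Hiroshima, Self-adjointness of the Pauli-Fierz Hamiltonian
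for arbitrary values of coupling constants, Ann. Henri Poincar\'e 3 (2002),
171--201.

\bibitem[Hi2]{Hi2} F. Hiroshima, Fiber Hamiltonians in non-relativistic quantum
electrodynamics, J. Funct. Anal. 252 (2007), 314--355; arXiv:math-ph/0607014.

\bibitem[KuSp]{KuSp} M. Kunze, H. Spohn, Slow motion of charges interacting through
the Maxwell field, Commun. Math. Phys. 212 (2000), 437--467.

\bibitem[LiLo]{LiLo} E. H. Lieb, M. Loss, Existence of atoms and molecules in
non-relativistic quantum electrodynamics, Adv. Theor. Math. Phys. 7 (2003),
667--710.

\bibitem[Po]{Po} S. Polzer, Renewal approach for the energy-momentum relation of
the Fr\"ohlich polaron, arXiv:2206.14425.

\bibitem[Sp]{Sp} H. Spohn, \emph{Dynamics of Charged Particles and Their Radiation
Field}, Cambridge University Press, 2004.

\bibitem[Ten]{Ten} L. Tenuta, Quasi-static limits in nonrelativistic quantum
electrodynamics, arXiv:0707.1215.

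\bibitem[TeTe]{TeTe} L. Tenuta, S. Teufel, Effective dynamics for particles coupled
to a quantized scalar field, Commun. Math. Phys. 280 (2008), 751--805.

\bibitem[Teu1]{Teu1} S. Teufel, Effective $N$-body dynamics for the massless Nelson
model and adiabatic decoupling without spectral gap, Ann. Henri Poincar\'e 3
(2002), 939--965.

\bibitem[Teu2]{Teu2} S. Teufel, \emph{Adiabatic Perturbation Theory in Quantum
Dynamics}, Lecture Notes in Mathematics 1821, Springer, 2003.

\bibitem[TeSp]{TeSp} S. Teufel, H. Spohn, Semiclassical motion of dressed
electrons, Rev. Math. Phys. 14 (2002), 1--28.

\end{thebibliography}
\end{document}
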